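\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\cl}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Fr}{Fr}
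\DeclareMathOperator{\inv}{inv}

\title[Zero-cycles over global function fields]{Zero-cycles on liftable rationally connected varieties over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global field of characteristic $p>0$, and let $X$ be a smooth projective separably rationally connected $K$-variety which lifts to characteristic zero. We prove Conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito for $X$: every family of local zero-cycle classes which is orthogonal to $\Br(X)$ comes from a zero-cycle on $X$. The $p$-primary part is included, and no regular model of $X$ is required. As a consequence, zero-cycles of every degree satisfy the Hasse principle on separably rationally connected complete intersections of dimension at least $3$, in every characteristic. We also show that adelic points orthogonal to $\Br(X)$ can be approximated by rational points over all constant extensions of large degree. The proofs rest on a connectedness theorem for spaces of sections with prescribed jets, and on the construction of flat cohomology classes with prescribed degrees on rational curves.
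\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global field, and let $X$ be a smooth projective geometrically connected $K$-variety. One would like to know which families of zero-cycles over the completions $K_v$ come from a zero-cycle over $K$. Global reciprocity imposes a necessary condition, which is expressed by the complex
\begin{equation}\label{eq:E}
\CH_0(X)\longrightarrow\prod_v\CH_0(X_{K_v})\longrightarrow\Hom(\Br(X),\Q/\Z).
\end{equation}
In this paper, $K$ is the function field of a curve with field of constants $\F_q$, of characteristic $p$.

\subsection{The local-global conjecture for zero-cycles}
Conjecture (E), due to Colliot-Th\'el\`ene--Sansuc \cite{CTS81}, Kato--Saito \cite{KS86} and Colliot-Th\'el\`ene \cite{CT95}, predicts that there is no other condition. In general the Chow groups must be completed. For rationally connected varieties, the conjecture takes the form of the exactness of \eqref{eq:E} itself; see \cite[Rappel 1.3]{HW20} for the formulation over number fields. It implies that the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree $1$.

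Over function fields, Saito \cite{Sai89} and Colliot-Th\'el\`ene \cite{CT99} related the problem to the integral Tate conjecture for one-cycles on a smooth projective model of $X$ over $\F_q$. Tian \cite{Tia25} followed this route for geometrically rational surfaces, building on his work with Koll\'ar \cite{KT25}.

\subsection{Separably rationally connected varieties}
In arbitrary dimension, the best result known to us is due to Tian--Xu \cite[Theorem 1.4]{TX26}. Assume that $X$ is separably rationally connected and has a flat projective model whose total space is smooth over $\F_q$, and let $\ell\neq p$ be a prime. They show that a family of local zero-cycles orthogonal to $\Br(X)[\ell^\infty]$ has the same classes in \'etale cohomology modulo $\ell^n$ as some global zero-cycle.

Three problems remain. The existence of the model is a case of resolution of singularities in positive characteristic. The conclusion concerns cohomology classes and not rational equivalence. Finally, the prime $p$ is excluded. The last restriction is already visible for hypersurfaces: if the degree is a power of $p$, the theorem gives no information on the existence of a zero-cycle of degree $1$.

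\subsection{Main results}
We say that $X$ is \emph{liftable} if it is the closed fiber of a smooth projective scheme over a complete discrete valuation ring of characteristic zero with residue field $K$. Smooth complete intersections are liftable, as one sees by lifting their equations to a Cohen ring. So is every $X$ such that $H^2(X,\mc T_X)=H^2(X,\mc O_X)=0$.

\begin{thm}\label{thm:main}
Let $K$ be a global field of positive characteristic, and let $X$ be a liftable smooth projective separably rationally connected $K$-variety. Then the complex \eqref{eq:E} is exact.
\end{thm}

There is no assumption on $p$, on $q$, or on the places of bad reduction, and the geometric Brauer group of $X$ may have $p$-torsion.

\begin{cor}\label{cor:ci}
Let $K$ be a global field of positive characteristic, and let $X\subset\P^N_K$ be a smooth separably rationally connected complete intersection of dimension at least $3$. Every family $(z_v)\in\prod_v\CH_0(X_{K_v})$ of classes of the same degree comes from $\CH_0(X)$. In particular, the index of $X$ is the least common multiple of the indices of the $X_{K_v}$.
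\end{cor}

General Fano complete intersections are separably rationally connected in every characteristic \cite{CZ14}. Our method also produces rational points. Fix a projective embedding of $X$. We call two points over an extension of $K_v$ \emph{$N$-close} if they have primitive homogeneous coordinates which are congruent modulo the $N$-th power of a uniformizer of $K_v$.

\begin{thm}\label{thm:points}
Let $K$ and $X$ be as in Theorem \ref{thm:main}, let $(x_v)$ be an adelic point of $X$ orthogonal to $\Br(X)$, let $S$ be a finite set of places of $K$, and let $N\geqslant1$. For every sufficiently large integer $r$, there exists a point of $X(K\F_{q^r})$ which is $N$-close to $x_v$ at every place above every $v\in S$.
\end{thm}

The point of Theorem \ref{thm:points} is that $r$ need not be divisible by any given integer, and in particular may be prime to $p$. We do not prove Conjecture (E) for varieties which do not lift. Liftability is used only in Section \ref{sec:5}.

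\subsection{Spaces of sections and proofs of the main results}
We view rational points as sections of a smooth non-proper model $Y\to C$ of $X$, which avoids resolution of singularities. As in \cite{KSz03,KT25}, the aim is to find a component of the space of sections which is fixed by Frobenius, and then to apply the Lang--Weil estimates.

In Section \ref{sec:2}, we organize the comb smoothing technique of \cite{Kol96,GHS03} into an action of a group of vertical rational curves on classes of sections. In Section \ref{sec:3}, we show that over $\cl\F_q$ all sections sufficiently close to given local points lie in one orbit (Theorem \ref{thm:jets}). This is easy after a finite base change $T\to C$. To come back from $T$, we reduce to $C=\P^1$ and rescale the cover until it acquires a sheet over the whole affine line. The local data are then globalized by a blow-up along the graph of a local section, a device used by Xu--Xu \cite{XX26}. The argument also gives weak approximation over $\cl\F_q(C)$. This is not new: it has been announced in greater generality by Starr--Tian, on the basis of a local-global principle for deformations; see \cite[\S1]{XX26}.

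It follows that a section and its Frobenius conjugate differ by a vertical class, which is the only obstruction. In Section \ref{sec:4}, we show that this class can be computed modulo algebraic equivalence. In Section \ref{sec:5}, we show that it is detected by line bundles and by classes in flat cohomology. These classes exist in characteristic zero by \cite{TX26}, and the lifting of very free curves forces them to have good reduction, even when their order is divisible by $p$. The main results are proved in Section \ref{sec:6}.

\subsection{Notation}
An \emph{SRC variety} is a smooth projective geometrically connected separably rationally connected variety of positive dimension. (The main results are trivial in dimension zero.) We use the basic properties of free and very free curves \cite[II.3, IV.3]{Kol96} without comment. For a projective variety $Z$ over an algebraically closed field, $B_1(Z)$ is the group of one-cycles modulo algebraic equivalence. Cohomology with coefficients in $\mu_n$ is flat cohomology.

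\section{Broken sections of a fibration over a curve}\label{sec:2}

In this section and the next, $k$ is an algebraically closed field.

\subsection{Connecting families}

\begin{lemma}\label{lem:H}
Let $X$ be an SRC $k$-variety.
\begin{enumerate}
\item For every $x\in X(k)$, the scheme of very free maps $f\colon\P^1\to X$ with $f(0)=x$ has a component $W$ such that the smooth morphism $W\to X$, $f\mapsto f(\infty)$, is surjective with geometrically integral generic fiber.
\item The scheme of all very free maps has a component $H$ such that the smooth morphism $H\to X\times X$, $f\mapsto(f(0),f(\infty))$, is surjective with geometrically integral generic fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Proposition 3.2]{TX26}. For (2), consider the stack of maps $f$ from two-pointed nodal curves $(\Gamma,q_1,q_2)$ of genus zero such that $H^1(\Gamma,f^*\mc T_X(-q_1-q_2))=0$. It is smooth over the product of $X\times X$ with the stack of curves. Gluing two members of $W$ at $0$ maps $W\times W$ to one component of this stack. This component surjects onto $X\times X$. Its generic fiber is smooth and connected, and receives a morphism from a geometrically integral variety, so it is geometrically integral. Irreducible curves are dense in every fiber, and parametrizing them gives $H$.
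\end{proof}

\subsection{Classes of sections}

\begin{defin}
A \emph{fibration} over a Noetherian scheme $A$ is a triple $(C,D,Y)$. Here $C\to A$ is a smooth projective curve with geometrically connected fibers, $D\subset C$ is the support of a relative effective divisor, and $Y\to C$ is a smooth separated morphism of finite type which is projective with SRC fibers over $U=C\setminus D$. A \emph{rational section} is a section of $Y$ over an open subset of $C$ containing $D$ and the generic point of every fiber of $C\to A$.
\end{defin}

By the valuative criterion, a rational section induces a section over every geometric point of $A$.

Let $(C,D,Y)$ be a fibration over $k$. A \emph{vertical curve} is a morphism from a connected nodal curve of genus zero to a fiber $Y_b$, with $b\in U$. A \emph{broken section} consists of a section, called the \emph{handle}, with finitely many vertical curves attached at distinct points. Broken sections and vertical curves form algebraic stacks $\mf M$ and $\mf N$, locally of finite type, and these are also defined for fibrations over a base.

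The handles of a family of broken sections form a rational section. Conversely, over a discrete valuation ring, every rational section arises in this way after a finite extension. Indeed, take the stable limit \cite{AO01} in a projective model of $Y_U$ over $C$, and contract the trees lying over $D$.

\begin{defin}
Let $V(Y)$ be the abelian group generated by the vertical curves, subject to two relations: the class is constant in connected families, and it is additive when two curves are glued at a point. To a broken section $f$ we associate the pair $[f]$ formed by its handle and the total class of its vertical curves. We let $\Pi(Y)$ be the quotient of $\{\text{sections}\}\times V(Y)$ by the smallest $V(Y)$-invariant equivalence relation for which $[f]$ is constant in connected families. Two sections are \emph{equivalent}, written $s\approx s'$, if $[s]$ and $[s']$ lie in the same $V(Y)$-orbit.
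\end{defin}

Constant curves have class zero. By the previous paragraph, the members of a rational section parametrized by an irreducible $k$-variety are equivalent. By spreading out, the set of equivalence classes does not change under extensions of the algebraically closed field $k$. Thus a rational section parametrized by any irreducible Noetherian $k$-scheme has a well-defined equivalence class.

\subsection{Attaching teeth}
Let $f\colon\Gamma\to Y$ be a broken section or a vertical curve, and let $q\in\Gamma$ be a smooth point, lying on the handle in the first case. Write $\mc T=\mc T_{Y/C}$. Let $\Def(\Gamma,q)$ be the space of first-order deformations of the pointed curve $(\Gamma,q)$ over $C$ which fix the image of $q$ in $C$. The obstruction to extending $f$ with $f(q)$ fixed is a linear map
\[
o\colon\Def(\Gamma,q)\longrightarrow H^1(\Gamma,f^*\mc T(-q)).
\]
We say that $f$ is \emph{unobstructed at $q$} if $o$ is surjective, and remains so on the subspace of deformations preserving any one given node. We let $\mf M^\circ\subset\mf M$ and $\mf N^\circ\subset\mf N$ be the open substacks of curves which are unobstructed at some point. A free vertical curve is unobstructed at every point. The following is a form of \cite[\S2]{GHS03}.

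\begin{lemma}\label{lem:teeth}
Let $f$ and $q$ be as above.
\begin{enumerate}
\item If $f$ is unobstructed at $q$, then evaluation at the marked point is smooth at $(f,q)$, and a general deformation of $f$ is irreducible. For a fibration over a base $A$, the stack $\mf M^\circ$ is smooth over $A$.
\item Suppose that $f$ is unobstructed at $q$ and that a vertical curve $R$ is unobstructed at $r$. The curve obtained by attaching $(R,r)$ at a smooth point of $\Gamma$ other than $q$ is unobstructed at $q$.
\item One can make $f$ unobstructed at $q$ by attaching very free vertical curves at general points.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stack of pointed domains is smooth over $C$, and $H^1(\Gamma,f^*\mc T(-q))$ is an obstruction space relative to it. The surjectivity of $o$ therefore gives smoothness. The condition at a node shows that this node persists only along a divisor.

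(2) Use the exact sequence
\[
H^1(R,\mc T(-r))\longrightarrow H^1(\Gamma\cup R,\mc T(-q))\longrightarrow H^1(\Gamma,\mc T(-q))\longrightarrow0,
\]
together with the deformations of the two parts, which preserve the new node.

(3) Attaching a free curve $R$ at $y\in\Gamma$ does not change $H^1$. By Serre duality, the dual of this space is $H^0(\Gamma,f^*\mc T^\vee\otimes\omega_\Gamma(q))$. Smoothing the new node displaces $f$ by a vector field with a simple pole at $y$, in the direction of the tangent vector $\xi$ of $R$ at the node. Hence the obstruction to this smoothing pairs with a section $\omega$ of the dual as a nonzero multiple of $\langle\omega(y),\xi\rangle$. A nonzero $\omega$ is nonzero at a general point of some component, and the tangent vectors of very free curves span $\mc T_{f(y)}$. So finitely many teeth make $o$ surjective, and two disjoint such sets of teeth give the claim.
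\end{proof}

In particular, $V(Y)$ is generated by the classes of free curves.

\subsection{Components of the stack of broken sections}

\begin{prop}\label{prop:components}
Let $(C,D,Y)$ be a fibration over $k$.
\begin{enumerate}
\item Let $f$ and $f'$ be broken sections, and suppose that $[f']=[f]+\gamma$ with $\gamma\in V(Y)$. One can successively attach free vertical curves to $f$ and to $f'$, of total classes $\delta$ and $\delta'$ with $\delta-\delta'=\gamma$, so as to obtain two points of the same component of $\mf M^\circ$.
\item Suppose that $k=\cl\F_q$, that the fibration is defined over $\F_q$, that $Y$ is quasi-projective, and that the Frobenius $\Fr$ fixes an element of $\Pi(Y)$. Then $Y\to C$ has a section over $\F_{q^r}$ for every sufficiently large $r$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be the set of components of $\mf M^\circ$, and let $X$ be the geometric generic fiber of $Y\to C$. Call a component $\rho$ of $\mf N^\circ$ \emph{simple} if every component of the stack of pointed members of $\rho$ contained in $X$ has a geometrically irreducible generic fiber over $X$. The component $h$ which contains the family $H$ of Lemma \ref{lem:H} is simple.

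\emph{Step 1: simple components act on $M$.} Let $m\in M$, and let $\rho$ be simple. Consider the stack of all ways of attaching a member of $\rho$, unobstructed at the point of attachment, to a member of $m$. It is smooth over the universal curve of $m$. This universal curve dominates $Y$ and has a dense open substack $m'\times C$, where $m'\subset m$ parametrizes sections. Since $\rho$ is simple, there is a connected finite separable cover $C'\to C$ such that the pointed members of $\rho$ have a geometrically irreducible generic fiber over $Y\times_CC'$. As $m'\times C'$ is irreducible, so is our stack. All the glued curves therefore lie in one component $m+\rho\in M$. The resulting operators commute, as one sees by attaching two teeth to the same section. Let $\widehat M$ be obtained from $M$ by inverting them.

\emph{Step 2: unobstructed teeth.} Let $\rho$ be any component of $\mf N^\circ$. Take a general member of $\rho$ in $X$, and attach to it, at a general point, the members of $H$ through that point. The component $\rho'$ containing these curves is simple. Indeed, placing the marked point on the member of $H$, the argument of Lemma \ref{lem:H} applies to one geometric component, and the others are conjugate to it.

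Now let $f\cup R$ be obtained by gluing members of $m$ and $\rho$ as in Step 1. We may deform the pair so that $R$ is general in $\rho$, and then attach a member of $h$ to $R$ so as to obtain a member of $\rho'$. The resulting broken section shows that
\begin{equation}\label{eq:add}
\text{the component of $f\cup R$ is $m+\rho'-h$ in $\widehat M$.}
\end{equation}
Thus $\rho$ defines an operator on $\widehat M$. These operators are additive under gluing of vertical curves: move the glued curve to general position, attach it to a member of $m$, and apply \eqref{eq:add}.

\emph{Step 3: arbitrary curves.} Given a broken section $f$, attach free teeth to make it unobstructed, take the component of the result, and subtract the teeth. The element of $\widehat M$ so obtained does not depend on the teeth. To see this, attach two sets of teeth at once, passing through a third general set if points of attachment coincide. It is locally constant in families, because free teeth deform with $f$. The same recipe associates an operator with every vertical curve. By Lemma \ref{lem:teeth}(2) and Step 2, these constructions are additive under gluing. We obtain an action of $V(Y)$ on $\widehat M$ and an equivariant map $\Pi(Y)\to\widehat M$. Moreover, $V(Y)$ is generated by the classes of simple components.

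(1) Attach teeth of total classes $\delta_0$ and $\delta_0'$ to $f$ and $f'$, to obtain members of components $m$ and $m'$. Write $\gamma+\delta_0'-\delta_0=\tau-\tau'$, where $\tau$ and $\tau'$ are sums of simple components. By Step 3, there is a sum $u$ of simple components such that $m+\tau+u=m'+\tau'+u$ in $M$. We may assume that one of the teeth on each handle is very free. Moving it sweeps out a dense subset of $Y$, so we may assume that it meets a free member of each of the finitely many simple components involved. Attaching these members proves (1).

(2) The group generated by $\Fr$ has finite orbits on components. Write the image of the fixed element in $\widehat M$ as $m-\tau$. Adding conjugates of $\tau$ to both terms, we may assume that $\tau$ is fixed. Then $\Fr(m)+u=m+u$ in $M$ for some sum $u$ of simple components, which we may again assume to be fixed. So $m+u$ is fixed. Its open subscheme of sections descends to a geometrically irreducible $\F_q$-scheme, and we conclude by the Lang--Weil estimates.
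\end{proof}

\subsection{Lifting over a Henselian base}
For a fibration over a local ring, a \emph{lift} of a section $s$ of the closed fiber is a rational section inducing $s$. Part (1) of the next lemma is a variant for rational sections of \cite[Theorem 1.5]{BS26}; see also \cite{Kol04}.

\begin{lemma}\label{lem:lift}
Consider a fibration over a Henselian Noetherian local ring $A$ with residue field $k$.
\begin{enumerate}
\item Every section of the closed fiber has a lift.
\item If $A$ is a discrete valuation ring, then lifts of equivalent sections are equivalent on the geometric generic fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Attach teeth to obtain a point of $\mf M^\circ$, lift it by smoothness, and take the handle.

(2) After a finite extension, the two lifts are the handles of families of broken sections. Apply Proposition \ref{prop:components}(1) to their closed fibers. The attached curves are free, so they can be attached over $A$. We obtain two $A$-points of one connected component of the smooth $A$-stack $\mf M^\circ$. The generic fiber of this component is smooth, connected and has a rational point, so it is geometrically connected.
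\end{proof}

\section{Sections with prescribed jets}\label{sec:3}

\subsection{Models of a germ}
Let $(C,S,Y)$ be a fibration over $k$. Let $A$ be a regular Henselian local $k$-algebra with residue field $k$, and let $P\subset\Spec A$ be open. Let $Z\subset C(k)$ be a finite set containing $S$, and let $O$ be the product of the Henselizations of $C_A$ at the points of $Z$.

By a \emph{germ} we mean a section $\sigma$ of $Y$ over an open subset of $\Spec O$, which contains $S\times P$ and the generic points of the closed fiber, and whose restriction to these generic points comes from a single section $\cl\sigma$ of $Y$ over $C\setminus S$. A \emph{model} of $\sigma$ is a fibration $(C_A,D,Y')$ over $A$, together with an identification of $Y'$ with $Y_A$ away from $D$, such that:
\begin{enumerate}
\item[(i)] $D$ contains $S_A$, and its closed fiber is contained in $Z$;
\item[(ii)] $\sigma$ is a section of $Y'$ in a neighborhood of $D$;
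\item[(iii)] the birational map $Y'\dashrightarrow Y_A$ is regular along the fibers over $S\times P$.
\end{enumerate}
By (ii), $\cl\sigma$ is a section of the closed fiber of $Y'$. By (iii), a rational section of $Y'$ gives a rational section of $Y$ over $P$.

\begin{lemma}\label{lem:model}
Every germ has a model $(C_A,D,Y')$. Given finitely many models $(C_A,D_i,Y_i)$, one may choose it so that $D\supset D_i$ and $Y'\dashrightarrow Y_i$ is regular along the fibers over $D_i$, for every $i$.
\end{lemma}

\begin{proof}
Choose a standard smooth affine neighborhood $Y^\circ\subset Y$ of the generic point of $\cl\sigma$. It is given over an open subset of $C\setminus S$ by equations $\Phi(u,v)=0$, with $\partial\Phi/\partial v$ invertible. The locus in $\Spec O$ where $\sigma$ is not a section of $Y^\circ$ is finite over $A$. It is therefore contained in a relative effective divisor $D$ satisfying (i), which we choose to contain the $D_i$. Let $g$ be an equation of $D$ in the semilocal ring $O_0$ of $C_A$ at $Z$.

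For a large integer $n$, choose $(u_0,v_0)$ with coordinates in $O_0[1/g]$ and congruent to $\sigma$ modulo $g^{3n}O$. The matrix $J=(\partial\Phi/\partial v)(u_0,v_0)$ is invertible over $O_0[1/g]$, and the pole orders of $u_0$, $v_0$ and $J^{-1}$ are bounded independently of $n$. By Taylor's formula,
\[
\Psi(u',v')=g^{-n}J^{-1}\Phi(u_0+g^{2n}u',\,v_0+g^nv')
\]
has coefficients in $O_0$ and is congruent to $v'$ modulo $g$. Over a neighborhood of $D$, the equations $\Psi=0$ thus define a smooth scheme. It is equal to $Y^\circ$ away from $D$, and $\sigma$ is a section of it. Glue it to the restriction of $Y_A$ to $C_A\setminus D$ to obtain $Y'$.

Let $Y_1$ be $Y_A$ or one of the given models, and let $x\in D$ be a point at which $\sigma$ is a section of $Y_1$. We claim that $Y'\dashrightarrow Y_1$ is regular along the fiber over $x$ if $n$ is large. Let $\phi$ be one of finitely many generators of the ring of an affine neighborhood of $\sigma(x)$ in $Y_1$. Over $O_x[1/g]$, the function $\phi$ is regular on a neighborhood of $\sigma$ in $Y^\circ$. Hence $\phi=Q_1/Q_2$ for polynomials $Q_j(u,v)$ with coefficients in $O_x[1/g]$ and $Q_2(\sigma)=1$. On $Y'$ we have $(u,v)\equiv\sigma$ modulo $g^n$. For large $n$, it follows that $Q_1$ and $Q_2$ are regular on $Y'$, with $Q_1\equiv\phi(\sigma)$ and $Q_2\equiv1$ modulo $g$. This proves the claim. The same bound on $n$ works near $x$, so (iii) and the last assertion follow by quasi-compactness.
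\end{proof}

\subsection{Descent from a finite cover}

\begin{prop}\label{prop:sheet}
Let $(\P^1,S,Y)$ be a fibration over $k$, let $t\colon T\to\P^1$ be a finite separable morphism from a smooth connected curve, and let $Y_T$ be the pullback fibration.
\begin{enumerate}
\item If $Y_T$ has a section, then so does $Y$.
\item If the pullbacks to $T$ of two sections of $Y$ are equivalent, then the two sections are equivalent.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the coordinate $z$ on $\P^1$ so that $\infty\notin S$ and $t$ is a local parameter at some point $o\in T$. Pulling $Y$ back along the maps $t/\lambda$ gives a fibration over $\Spec k[\lambda,\lambda^{-1}]$, with fiber $Y_T$ at $\lambda=1$. Let $\Omega$ be an algebraic closure of $k(\!(\lambda)\!)$, and let $Y_\lambda$ be the fiber over $\Omega$. By Lemma \ref{lem:lift} at $\lambda=1$, the hypothesis of (1) or (2) holds over an algebraic closure of $k(\lambda)$, and hence for $Y_\lambda$. It therefore suffices to construct a map $\theta$ from the sections of $Y_\lambda$ to the equivalence classes of sections of $Y$, which is constant on equivalence classes and sends the pullback of a section $s$ to the class of $s$.

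\emph{Construction of $\theta$.} Over $k[\![\lambda]\!]$, consider the closed subscheme $\{t=\lambda z\}$ of $T\times\A^1$. A neighborhood $\Sigma$ of the component $\{o\}\times\A^1$ of its closed fiber is \'etale over $\A^1_{k[\![\lambda]\!]}$, and the map is an isomorphism on closed fibers. Let $\sigma$ be a section of $Y_\lambda$, defined over the fraction field of a finite extension $A$ of $k[\![\lambda]\!]$. Its restriction to $\Sigma$ extends to the generic point of the closed fiber, by properness. It thus defines a germ for every finite set $Z$ with $S\subset Z\subset\A^1(k)$, where $P$ is the generic point of $\Spec A$.

Choose a model of this germ, and a lift of $\cl\sigma$ in this model. Let $\theta(\sigma)$ be the class of the resulting section of $Y$ over $\Omega$. It is independent of the lift by Lemma \ref{lem:lift}(2) and (iii). It is independent of the model, since by Lemma \ref{lem:model} a lift in a suitable third model is a lift in two given ones. If $\sigma$ is the pullback of $s$, then $Y_A$ is a model and $s$ is a lift, so $\theta(\sigma)$ is the class of $s$.

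\emph{Invariance of $\theta$.} Let $(\sigma_x)$ be the handles of a family of broken sections of $Y_\lambda$ over a smooth connected $\Omega$-curve $P$. We must show that $\theta(\sigma_x)$ does not depend on $x\in P(\Omega)$. Descend the family and the smooth completion of $P$ to the fraction field of a finite extension $R$ of $k[\![\lambda]\!]$, and choose a regular projective model $\mc P$ over $R$. Its closed fiber $\mc P_0$ is connected.

Let $R'$ be the local ring of $\Sigma_R$ at the generic point of its closed fiber. The family gives a rational map from the regular surface $\mc P_{R'}$ to a projective $R'$-scheme. Elimination of indeterminacy on a regular surface terminates, so after blowing up closed points of $\mc P$ this map is defined above every closed point of $\mc P_0$.

Fix a closed point $c\in\mc P_0$. The family now defines a germ $\sigma$ over the Henselization of $\mc P$ at $c$, relative to the preimage of $P$. Choose a model $Y'$, and a lift $\tau$ of $\cl\sigma_c$. Spread them out to a connected \'etale neighborhood $\mc P'$ of $c$, over which conditions (ii) and (iii) still hold and $D$ lies in $\A^1$. Over the preimage of $P$, which is irreducible, $\tau$ is a rational section of $Y$. Let $\theta_c$ be its class.

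Let $c'$ be a closed point of $\mc P'_0$ such that $\tau_{c'}\approx\cl\sigma_{c'}$ in $Y'_{c'}$. If $x\in P(\Omega)$ specializes to the image of $c'$, then $Y'$ pulls back to a model of $\sigma_x$, and Lemma \ref{lem:lift}(2) gives $\theta(\sigma_x)=\theta_c$. This applies to $c'=c$. It also applies to a general point $c'$ of any component of $\mc P'_0$ through $c$. Indeed, along a branch of this component at $c$, both $\tau$ and $\cl\sigma$ are lifts of $\cl\sigma_c$. By Lemma \ref{lem:lift}(2) they are equivalent at the geometric generic point, and hence at all but finitely many closed points.

Thus $\theta(\sigma_x)$ depends only on the specialization of $x$, and its value at any $c$ equals its value at a general point of every component through $c$. Since $\mc P_0$ is connected, it is constant.
\end{proof}

\subsection{The connectedness theorem}
We call a finite set $S\subset C$ \emph{saturated} if it is the preimage of a finite set under a finite morphism $C\to\P^1$ which is \'etale outside $S$. Every finite set is contained in a saturated one. Given points $x_v\in Y(\widehat{\mc O}_v)$ for $v\in S$, we write $Y(x,N)\to Y$ for the dilatation along the $x_v$ modulo $\mf m_v^N$; see \cite[\S3.2]{BLR90}. It is a fibration whose fibers over $S$ are affine spaces. Its sections are the sections of $Y$ congruent to the $x_v$ modulo $\mf m_v^N$.

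We will use the following theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB89}. Let $W$ be a smooth geometrically irreducible variety over a global field $L$, and let nonempty open subsets of $W(L_v)$ be given for finitely many places $v$. Then $W$ has a point over a finite separable extension of $L$, totally split at these places, all of whose conjugates lie in the given open subsets. The same holds for function fields of curves over $\cl\F_p$, because points over the Henselizations are dense and descend to a finite field of constants.

\begin{thm}\label{thm:jets}
Let $k=\cl\F_p$, let $(C,S,Y)$ be a fibration over $k$ with $Y$ quasi-projective and $S$ saturated, and let $x_v\in Y(\widehat{\mc O}_v)$ for $v\in S$.
\begin{enumerate}
\item For every $N$, the fibration $Y(x,N)$ has a section.
\item For $N$ sufficiently large, any two sections of $Y(x,N)$ are equivalent as sections of $Y$.
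\end{enumerate}
\end{thm}

\begin{proof}
The Weil restriction of $Y$ along $C\to\P^1$ is a fibration with the same sections and local points, and its rational sections give rational sections of $Y$. We may thus assume that $C=\P^1$. Let $L=k(C)$, and let $X$ be the generic fiber.

(1) By Moret-Bailly's theorem, $Y(x,N)$ has a section over some separable cover $T$. Apply Proposition \ref{prop:sheet}(1).

(2) Choose a finite separable extension $L_1/L$ over which the family $H$ of Lemma \ref{lem:H} is defined. Enlarging $L_1$, we may assume that for every place $w$ of $L_1$ above a point $v\in S$ there is $f_w\in H(L_{1,w})$ with $f_w(0)=x_v$. Call $f\in H(L_{1,w})$ \emph{small} if it extends to a rational map $\A^1_{\widehat{\mc O}_w}\dashrightarrow Y$ which is regular along the closed fiber. Replace $f_w(a)$ by $f_w(\pi_w^ea)$, where $\pi_w$ is a uniformizer and $e$ is large. Then the coordinates of $f_w$ on an affine neighborhood of $x_v$ are quotients of integral polynomials whose denominators are congruent to $1$. So $f_w$ and all nearby maps are small.

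Let $H_2=\{(f,f')\in H\times H: f(1)=f'(1)\}$. The morphism $H_2\to X\times X$ given by $(f(0),f'(0))$ is smooth. By Lemma \ref{lem:H}(2), its fibers over a dense open subset $X_2\subset(X\times X)_{L_1}$ are geometrically irreducible. It sends $(f_w,f_w)$ to $(x_v,x_v)$. By the implicit function theorem, if $N$ is large, then for any two sections $s$ and $s'$ of $Y(x,N)$ the fiber over $(s,s')$ contains a nonempty open set of pairs of small maps, at every $w$.

By Lemma \ref{lem:teeth} for $Y(x,N)$, each of $s$ and $s'$ is equivalent to the members of a family of sections of $Y(x,N)$ which dominates $Y$. So we may assume that $(s,s')\in X_2$. Moret-Bailly's theorem gives a separable cover $T$ and a $k(T)$-point $(f,f')$ of the fiber which is small at all places above $S$. Then $f$ and $f'$ are rational sections of $Y_T$ parametrized by $\A^1_k$. Hence $s_T=f(0)\approx f(1)=f'(1)\approx f'(0)=s'_T$, and we conclude by Proposition \ref{prop:sheet}(2).
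\end{proof}

\section{Rational curves and algebraic equivalence}\label{sec:4}

For an SRC variety $Z$ over an algebraically closed field, define $V(Z)$ as in Section \ref{sec:2}, using genus zero curves on $Z$. The relations in $V(Z)$ come from families of genus zero only. We now show that curves of higher genus give no new relations. We use the main theorem of Koll\'ar--Tian \cite{KT25}: if two morphisms from connected nodal curves to a smooth projective variety define algebraically equivalent cycles, then, after one and the same curve is attached to both, they become members of a connected family of morphisms from nodal curves.

\begin{prop}\label{prop:VB}
Let $Z$ be an SRC variety over $k=\cl\F_p$. There is a homomorphism $B_1(Z)\to V(Z)$ which sends $f_*[\P^1]$ to the class of $f$, for every $f\colon\P^1\to Z$.
\end{prop}

\begin{proof}
For a smooth projective connected curve $C$, write $\Pi_C$ for the set $\Pi$ of the fibration $(C,\varnothing,Z\times C)$. The group acting on it is $V(Z)$. All constant maps have the same class $[c]\in\Pi_C$.

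\emph{Step 1: the action on $\Pi_C$ is transitive.} Let $f\colon C\to Z$ be a morphism, and let $S\subset C$ be saturated. For $v\in S$, lift a very free curve to a morphism $\phi_v\colon\P^1\to Z$ over $\mc O^h_{C,v}$ with $\phi_v(0)=f$ and $\phi_v(1)=c$. Put $A=k[\![\epsilon]\!]$, and let $P$ be its generic point. The formula
\[
\sigma=\phi_v\bigl(\epsilon/(\epsilon+\pi_v^N)\bigr)
\]
defines a germ for the dilatation $Y_N=(Z\times C)(c,N)$, with $\cl\sigma=f$; compare \cite{RS09}. Take a lift of $f$ in a model of $\sigma$. Its generic member is a section of $Y_N$, and is equivalent to $f$ in $(C,\varnothing,Z\times C)$. By spreading out, $f$ is equivalent to a section of $Y_N$ over $k$. For large $N$, Theorem \ref{thm:jets}(2) gives $f\approx c$.

Call $C$ \emph{good} if the action is also free. In this case, define $r(f)\in V(Z)$ by $[f]=[c]+r(f)$. The line $\P^1$ is good and $r(f)$ is the class of $f$, since taking the class defines an equivariant map $\Pi_{\P^1}\to V(Z)$. For a morphism from a nodal curve whose normalized components are good, let $r$ be the sum over these components.

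\emph{Step 2: specialization.} Let $\mc C$ be a nodal curve over $k[\![\epsilon]\!]$ with smooth geometrically connected generic fiber, and suppose that the normalized components of $\mc C_0$ are good. Let $f$ be a broken section on the geometric generic fiber, and let $f_0$ be its limit as a stable map to $\mc C_0\times Z$. The domain of $f_0$ is obtained from $\mc C_0$ by inserting rational curves. We claim that $r(f_0)$ is constant when $f$ varies in a connected family.

We may assume that the family is parametrized by an irreducible curve. The stack of stable maps is proper with finite diagonal \cite{AO01}. So, after an alteration, the family extends over a proper model of this curve, whose closed fiber is connected. Over a finite normal cover of a component of the closed fiber, cut the family along the nodes of its generic member. We obtain families of genus zero curves, and families of broken sections over the normalized components of $\mc C_0$. On each of these $r$ is constant, which proves the claim.

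\emph{Step 3: every curve is good.} Suppose that $[c]=[c]+\gamma$ in $\Pi_C$. By Proposition \ref{prop:components}(1), two broken sections with constant handle and vertical classes $\delta$ and $\delta'$, with $\delta-\delta'=\gamma$, lie in one component of $\mf M^\circ$. Choose a family of nodal curves over a smooth connected curve which has $C$ as one fiber and a curve with rational components as another. The two broken sections deform along this family, with the same vertical curves. As in Lemma \ref{lem:lift}(2), they lie in one component over the geometric generic point. Step 2 at the second fiber gives $\delta=\delta'$.

\emph{Step 4: $r$ is constant in connected families of nodal curves.} After base change and cutting along nodes, we may assume that the base is a smooth connected curve and that the general fiber is smooth and connected. Let $f_b$ be a member with smooth domain. By Proposition \ref{prop:components}(1), we may attach free curves of classes $\delta$ and $\delta'$ to $c$ and $f_b$, with $\delta-\delta'=r(f_b)$, so that the results lie in one component of $\mf M^\circ$. Their deformations lie in one component over the geometric generic point. Specializing at any point $b'$, Step 2 gives $\delta=r(f_{b'})+\delta'$.

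Finally, define $r$ on one-cycles by linearity, using normalizations. Two algebraically equivalent effective cycles can be made into connected nodal curves by adding the same rational curves to both. By the theorem of Koll\'ar--Tian and Step 4, the value of $r$ on a morphism from a nodal curve depends only on its class in $B_1(Z)$.
\end{proof}

\section{Flat cohomology classes with prescribed degrees}\label{sec:5}

Let $Y$ be a regular quasi-projective scheme over a Noetherian ring, and let $\alpha\in H^2(Y,\mu_n)$. For a proper nodal curve $\Gamma$ over an algebraically closed field, we have $H^2(\Gamma,\mu_n)=\Pic(\Gamma)/n$. So $\alpha$ has a total \emph{degree} in $\Z/n$ on every morphism $\Gamma\to Y$. This degree is constant in connected families. Indeed, the image of $\alpha$ in $\Br(Y)$ is represented by an Azumaya algebra. Such an algebra splits on a proper relative curve over a strictly Henselian discrete valuation ring \cite[Theorem 1.8]{CTOP02}, and there $\alpha$ comes from a line bundle.

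\begin{thm}\label{thm:classes}
Let $K$ be a global field of characteristic $p$, let $X$ be a liftable SRC $K$-variety, and put $B=B_1(X_{\cl K})$ and $G=\Aut(\cl K/K)$.
\begin{enumerate}
\item The group $B$ is finitely generated, and is generated by free rational curves. Every $G$-invariant homomorphism $B\to\Z$ has a nonzero multiple given by a line bundle on $X$.
\item For every $n\geqslant1$ and every $G$-invariant homomorphism $\varphi\colon B\to\Z/n$, there is a class $\alpha\in H^2(X,\mu_n)$ whose degree on every rational curve of $X_{\cl K}$ is given by $\varphi$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mc X\to\Spec R$ be a lift of $X$, let $F$ be the fraction field of $R$, and put $\widetilde X=\mc X_{\cl F}$. This is a rationally connected variety of characteristic zero. Tian--Xu \cite[Corollary 1.8]{TX26} proved that $B_1(Z)\simeq H_2(Z(\mathbb C),\Z)$ for every smooth projective rationally connected complex variety $Z$. Such a variety is simply connected and satisfies $H^2(Z,\mc O_Z)=0$. By the Lefschetz principle, $B_1(\widetilde X)$ is finitely generated, its homomorphisms to $\Z$ are given by line bundles, and taking degrees gives an isomorphism
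\begin{equation}\label{eq:char0}
H^2(\widetilde X,\mu_n)\xrightarrow{\ \sim\ }\Hom(B_1(\widetilde X),\Z/n).
\end{equation}

(1) The group $B$ is generated by rational curves \cite[Theorem 1.3]{TZ14}, and hence by free ones (Lemma \ref{lem:teeth}). Free curves lift, so the specialization map $B_1(\widetilde X)\to B$ is surjective. Thus $B$ is finitely generated, and its homomorphisms to $\Z$ are given by line bundles on $X_{\cl K}$. Taking norms to $K$ gives the last assertion.

(2) Let $R'$ be the strict Henselization of $R$, with fraction field $F'$ and residue field $K_s$, and let $I=\operatorname{Gal}(\cl F/F')$. We claim that the restriction map
\begin{equation}\label{eq:extend}
H^2(\mc X_{R'},\mu_n)\longrightarrow H^2(\widetilde X,\mu_n)^I
\end{equation}
is bijective. Choose $x\in\mc X(R')$. Since $H^1(\widetilde X,\mu_n)=0$, the Hochschild--Serre spectral sequence identifies the target with the group of classes in $H^2(\mc X_{F'},\mu_n)$ which vanish at $x$. We have $H^2(R',\mu_n)=0$, $\Pic(\mc X_{R'})=\Pic(\mc X_{F'})$ and $\Br(\mc X_{R'})\subset\Br(\mc X_{F'})$. By the Kummer sequence, it remains to show that every $a\in\Br(\mc X_{F'})$ with $a(x)=0$ extends to $\mc X_{R'}$. By purity \cite{Ces19}, it is enough to extend $a$ at the generic point $\xi$ of the closed fiber.

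Let $\mc W$ be the $R'$-scheme of very free maps $f\colon\P^1\to\mc X_{R'}$ with $f(0)=x$. The evaluation $e\colon\mc W\to\mc X_{R'}$ at $\infty$ is smooth. Since $\Br(\P^1_L)=\Br(L)$ for every field $L$, the class $e^*a$ vanishes at every field-valued point of $\mc W_{F'}$. The morphism $e$ has a section over the strict Henselization at $\xi$, so $a$ is split by an unramified extension. It therefore has a residue $\partial a\in H^1(\kappa(\xi),\Q/\Z)$, which vanishes if and only if $a$ extends at $\xi$. Let $w$ be the generic point of the component of the closed fiber of $\mc W$ given by Lemma \ref{lem:H}(1). The local rings at $\xi$ and $w$ have a common uniformizer, so $\partial a$ vanishes over $\kappa(w)$. As $\kappa(\xi)$ is algebraically closed in $\kappa(w)$, we get $\partial a=0$. This proves the claim. (The argument is based on Koll\'ar's lifting of $R$-equivalence \cite{Kol04}; see \cite{BN23} for an approach to wild Brauer classes through differential forms.)

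The pullback of $\varphi$ to $B_1(\widetilde X)$ is invariant under $\operatorname{Gal}(\cl F/F)$. By \eqref{eq:char0} and \eqref{eq:extend}, it corresponds to a unique class on $\mc X_{R'}$, which is therefore $G$-invariant. Its restriction to $X_{K_s}$ has degree $\varphi$ on free curves, because these lift, and hence on all rational curves. Finally, $\Pic(X_{K_s})$ is torsion-free, since $X_{\cl K}$ is simply connected and has no nonzero global $1$-forms. The Hochschild--Serre spectral sequence thus gives an exact sequence
\[
H^2(X,\mu_n)\longrightarrow H^2(X_{K_s},\mu_n)^G\longrightarrow H^3(K,\mu_n).
\]
The last group is zero, because $\Br(K)$ is divisible and $H^3(K,\mathbb G_m)=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:points}}\label{sec:6}

We keep the notation of Theorem \ref{thm:classes}. The group of coinvariants $B_G$ is finitely generated. Choose homomorphisms $\varphi_1,\dots,\varphi_m\colon B_G\to\Z/n$ which are jointly injective on its torsion subgroup, and let $\alpha_1,\dots,\alpha_m\in H^2(X,\mu_n)$ be classes given by Theorem \ref{thm:classes}(2). We evaluate them on points through their images in $\Br(X)$. Theorem \ref{thm:points} is the case $K'=K$ of the following statement.

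\begin{thm}\label{thm:technical}
Let $K'/K$ be a finite separable extension whose absolute Galois group has the same image in $\Aut(B)$ as $G$. Then the conclusion of Theorem \ref{thm:points} holds over $K'$ for every adelic point of $X_{K'}$ which is orthogonal to $\alpha_1,\dots,\alpha_m$.
\end{thm}

\begin{proof}
The coinvariants of $B$ are the same over $K$ and $K'$. To simplify notation, we write $K=\F_q(C)$ for $K'$. Enlarge $S$ so that it is saturated, so that $X$ has a smooth projective model $Y_U$ with SRC fibers over $U=C\setminus S$, and so that the $\alpha_i$ extend to $Y_U$. By N\'eron smoothening \cite[\S3.1]{BLR90}, $Y_U$ extends to a quasi-projective fibration $(C,S,Y)$ over $\F_q$ with $x_v\in Y(\widehat{\mc O}_v)$ for $v\in S$.

We first arrange that the $\alpha_i$ extend to $Y$. We have $\sum_{v\in S}\inv_v\alpha_i(x_v)=0$. By class field theory, we may subtract from $\alpha_i$ an element of $H^2(U,\mu_n)$ so that $\alpha_i(x_v)=0$ for all $v\in S$. This does not change degrees on vertical curves. The Brauer class of $\alpha_i$ now vanishes on an \'etale neighborhood of $x_v$ in $X_{K_v}$ with trivial residue extension. By Hensel's lemma, for $N'$ large, every point with values in a complete extension of $K_v$ and congruent to $x_v$ modulo $\mf m_v^{N'}$ lifts to this neighborhood. Hence the Brauer class vanishes over the completion of $K(X)$ along the fiber of $Y(x,N')$ at $v$, and so it is unramified there. Replace $Y$ by $Y(x,N')$, with $N'$ so large that its sections are $N$-close to the $x_v$. By purity, the Brauer classes extend to $Y$. Line bundles extend as well, so the $\alpha_i$ extend to $H^2(Y,\mu_n)$.

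Let $\cl Y$ be the base change of $Y$ to $\cl\F_q$, and put $V=V(\cl Y)$. By Theorem \ref{thm:jets}(1), $\cl Y$ has a section $s$ which is as close as we wish to the $x_v$ at all points above $S$. The section $\Fr(s)$ is equally close. By Theorem \ref{thm:jets}(2), we may thus assume that
\[
[\Fr(s)]=[s]+\beta\quad\text{in }\Pi(\cl Y),\qquad\beta\in V.
\]
Line bundles on $Y$ and the classes $\alpha_i$ are defined over $\F_q$, so they have the same degree on $s$ and on $\Fr(s)$. Degrees are constant in families of broken sections. Therefore all these classes have degree zero on $\beta$.

Choose $b\in U(\cl\F_q)$, and consider the composite
\[
\psi\colon B\longrightarrow B_1(\cl Y_b)\longrightarrow V(\cl Y_b)\longrightarrow V,
\]
where the first map is a specialization map and the second is given by Proposition \ref{prop:VB}. It sends a rational curve of $X_{\cl K}$ to the common class of its specializations. Since rational curves generate $B$, the map $\psi$ is Galois-equivariant and preserves degrees. It is surjective, because $V$ is generated by free curves, and these deform to the generic fiber.

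Let $\beta'\in B_G$ be the class of a preimage of $\beta$. By Theorem \ref{thm:classes}(1), every homomorphism $B_G\to\Z$ vanishes on $\beta'$, so $\beta'$ is torsion. We also have $\varphi_i(\beta')=0$ for all $i$, so $\beta'=0$. It follows that $\beta=\gamma-\Fr(\gamma)$ for some $\gamma\in V$. Then $[s]+\gamma$ is fixed by $\Fr$, and Proposition \ref{prop:components}(2) concludes the proof.
\end{proof}

The passage from points to zero-cycles, through an extension which does not change the relevant Galois action, follows an idea of Liang \cite{Lia13}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(z_v)$ be orthogonal to $\Br(X)$. Orthogonality to $\Br(K)$ implies that the $z_v$ have the same degree. From now on we use only this fact and orthogonality to the $\alpha_i$. Choose a nonempty finite set $S$ of places outside of which $X$ has a smooth projective model with SRC fibers to which the $\alpha_i$ extend. For $v\notin S$, the degree map is injective on $\CH_0(X_{K_v})$ by \cite[Theorem 5]{KSz03}. It thus suffices to find a zero-cycle on $X$ which is rationally equivalent to $z_v$ for all $v\in S$.

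Fix a closed point $Q\in X$. For $v\in S$, choose a geometrically integral curve in $X_{K_v}$ which contains the supports of $z_v$ and $Q$ and is regular there. Add a large multiple of $Q$ to all the $z_v$. By the theorems of Riemann--Roch and Bertini on these curves, we may then assume that, for $v\in S$, the cycle $z_v$ is a finite \'etale subscheme $\Spec L_v\subset X_{K_v}$, of degree $d$ independent of $v$.

Let $K_0/K$ be the finite Galois extension through which $G$ acts faithfully on $B$, and let $v_0\notin S$ be unramified in $K_0$. By weak approximation and Krasner's lemma, there is a separable extension $K'/K$ of degree $d$, totally ramified at $v_0$, with $K'\otimes_KK_v\simeq L_v$ for $v\in S$. It is linearly disjoint from $K_0$. The $z_v$ give points $x_w\in X(K'_w)$ at the places $w$ above $S$. At the other places, choose arbitrary points; they exist by \cite{Esn03} and Hensel's lemma. The adelic point $(x_w)$ is orthogonal to the $\alpha_i$.

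For $w$ above $S$, there is a very free curve through $x_w$ defined over $K'_w$ \cite[Theorem 1.4]{Kol99}. Deform it, keeping a second rational point fixed. By Hensel's lemma, there is an integer $N$ such that, over every finite extension of $K'_w$, every point which is $N$-close to $x_w$ is rationally equivalent to $x_w$. By Theorem \ref{thm:technical}, for every large $r$ there is a point over the constant extension of $K'$ of degree $r$ which is $N$-close to the $x_w$ at all places above $S$. Its push-forward $y_r\in\CH_0(X_{K'})$ is equal to $r[x_w]$ over $K'_w$. The push-forward of $y_{r+1}-y_r$ to $X$ is then equal to $z_v$ for every $v\in S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ci}]
Lift $X$ to a complete intersection. By the Lefschetz hyperplane theorem and the proof of Theorem \ref{thm:classes}(1), the group $B$ is a quotient of $\Z$. The degree shows that $B\simeq\Z$, with trivial Galois action. Hence $B_G$ is torsion-free, and no classes $\alpha_i$ are needed. The proof of Theorem \ref{thm:main} therefore applies to every family of local classes of the same degree.
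\end{proof}

\end{document}
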